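\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{The sharp constant in Steklov's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Steklov's problem asks how large the orthonormal polynomial of degree $n$ can be when the density of the measure is bounded below by $\delta$. Aptekarev, Denisov and Tulyakov proved that the maximal size is of order $\sqrt n$. We show that the maximum divided by $\sqrt n$ has a limit, and we compute this limit for every $\delta$, both on the unit circle and at each interior point of $[-1,1]$. The asymptotically extremal weights are obtained by writing down the polynomial first and then redistributing mass within a family of measures with identical moments.
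\end{abstract}

\section{Introduction}

Let $m$ be the normalized arc length on the unit circle $\T$. For a measure $\mu$ on $\T$, let $\varphi_n(z;\mu)$ be the orthonormal polynomial of degree $n$ with positive leading coefficient. Given $\delta\in(0,1)$, put
$$
M_{n,\delta}:=\sup\Big\{\max_{z\in\T}|\varphi_n(z;\mu)|\;:\;\mu(\T)=1,\;\;\mu\ge\delta m\Big\}.
$$
Similarly, let $p_n(x;\nu)$ be the orthonormal polynomials of a measure $\nu$ on $[-1,1]$. For $\delta\in(0,1/2)$ and $x\in(-1,1)$ put
$$
M_{n,\delta}(x):=\sup\big\{|p_n(x;\nu)|\;:\;\nu([-1,1])=1,\;\;\nu(\mathrm dt)\ge\delta\dd t\big\}.
$$
{\it Steklov's problem} is to find how these quantities grow with $n$.

In 1921 Steklov \cite{Steklov} conjectured that $p_n(x;\nu)$ is bounded in $n$ whenever the weight is bounded away from zero. Rakhmanov disproved the conjecture \cite{Rakh1} and later found the growth of $M_{n,\delta}$ up to a logarithmic factor \cite{Rakh2}. The exact order is due to Aptekarev, Denisov and Tulyakov \cite{ADT}, who proved that
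\begin{equation}\label{ADT}
C(\delta)\sqrt n\le M_{n,\delta}\le\min\bigg\{\sqrt{\frac{n+1}{\delta}},\;\frac1{\sqrt\delta}\bigg(1+\sqrt{\frac{n(1-\delta)}{\delta}}\bigg)\bigg\}
\end{equation}
with some $C(\delta)>0$. Subsequent work has dealt with narrower classes of weights and with other norms, see \cite{AAD,Denisov}. As far as we know, \eqref{ADT} has remained the best result on the original extremal problem. It leaves open whether $M_{n,\delta}/\sqrt n$ converges, and what the limit should be.

We answer both questions. We prove that
$$
\lim_{n\to\infty}\frac{M_{n,\delta}^2}{n}=\frac{e^{-I(\delta)}}{\delta},\qquad
\lim_{n\to\infty}\frac{M_{n,\delta}(x)^2}{n}=\frac{e^{-I(\delta,x)}}{\pi\delta\sqrt{1-x^2}},
$$
where $I(\delta)$ and $I(\delta,x)$ are explicit integrals, given in \eqref{I_circle} and \eqref{I_interval}. For example, if $\pi\delta(1-|x|)\ge1-2\delta$, then the second limit equals
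\begin{equation}\label{closed}
\frac{(1-2\delta)\,e^{-8\mathcal G/\pi}}{2\pi^2\delta^2(1-x^2)},
\end{equation}
where $\mathcal G$ is Catalan's constant.

The construction rests on the idea of Kuznetsov's paper \cite{Kuz}. For a suitable entire function $f$ and a function $w$ that is analytic in the upper half-plane with $\sup|w|<1$, he uses the identity
\begin{equation}\label{Kuz}
\frac{1-|w|^2}{|wf-\bar f|^2}=\frac1{|f|^2}+2\re\frac{w}{\bar f(\bar f-wf)}
\end{equation}
on the real line and shows, by Cauchy's theorem, that the last term does not contribute to any moment. Thus $f$ fixes the moments, and $w$ is free to reshape the density. In Steklov's problem the polynomial depends only on the moments, whereas the constraint concerns the density, so this freedom is exactly what is needed.

For polynomials the resulting family of weights is classical (see \cite{Simon}), and it also underlies the lower bound in \eqref{ADT}. We take from \cite{ADT,Denisov} the device of building $\varphi_n$ from a low-degree polynomial and its reversal, using smoothed fractional powers of $1-z$. The new point is a choice of the polynomial and of the free parameter that loses no constant factor. The matching upper bound comes from a new inequality for the argument of the Herglotz transform of $|Q|^2\mu$, where $Q$ is a paraorthogonal polynomial. Such transforms were studied by Khrushchev \cite{Khr}, and recovering them from their argument is familiar from the theory of the spectral shift function \cite{GS}.

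Section \ref{sec_results} contains the two theorems and their proofs. In Section \ref{sec_explicit} we evaluate the constants in several cases and compare them with \eqref{ADT}.

\section{Results}\label{sec_results}

We begin with notation. The open unit disk is $\D$, and $P_\zeta(z):=(1-|\zeta|^2)/|z-\zeta|^2$ is the Poisson kernel. Let $\mathcal P_N$ be the space of polynomials of degree at most $N$. For $S\in\mathcal P_N$ put $S^*(z):=z^N\overline{S(1/\bar z)}$. An analytic function in $\D$ is {\it real} if its Taylor coefficients are real, and a function on $\T$ is {\it even} if it is invariant under $z\mapsto\bar z$. The symbols $\lesssim$ and $\asymp$ denote one-sided and two-sided bounds with constants independent of $N$ and $z$. We will use Privalov's theorem \cite{Zygmund}: if an integrable function is H\"older continuous on an open arc, then its conjugate function is locally H\"older continuous there.

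Both limits are expressed through the following function.

\begin{definition}\label{def_y}
For $s>0$, let $y(s)$ be the point at which the strictly convex function
$$
\gamma\mapsto\gamma+\frac{s}{1-\cos\gamma},\qquad 0<\gamma\le\pi/2,
$$
attains its minimum. Put $y(0):=0$.
\end{definition}

By differentiation, $y(s)=\pi/2$ for $s\ge1$, and
\begin{equation}\label{tau}
y(s)=2\arctan\tau,\qquad s=\frac{2\tau^3}{1+\tau^2},\qquad 0\le s\le1.
\end{equation}
Hence $y$ is nondecreasing and H\"older continuous, and $y(s)\sim(4s)^{1/3}$ as $s\to0$. For $\delta\in(0,1)$ we define $\kappa>0$ and $I(\delta)$ by
\begin{equation}\label{I_circle}
\frac2\pi\int_0^{\pi/2}\frac{\mathrm d\theta}{1-\cos y(\kappa\sin\theta)}=\frac1\delta,\qquad
I(\delta):=\frac2\pi\int_0^{\pi/2}\frac{y(\kappa\sin\theta)}{\sin\theta}\dd\theta.
\end{equation}
For $\delta\in(0,1/2)$ and $|x|<1$ we define $\kappa_x>0$ and $I(\delta,x)$ by
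\begin{equation}\label{I_interval}
\int_{-1}^1\frac{\mathrm dt}{1-\cos y(\kappa_x|t-x|)}=\frac1\delta,\qquad
I(\delta,x):=\frac1\pi\int_{-1}^1\frac{y(\kappa_x|t-x|)}{|t-x|}\dd t.
\end{equation}
The integrals on the left are continuous and strictly decreasing in $\kappa$ and $\kappa_x$, with ranges $(1,\infty)$ and $(2,\infty)$. So all four quantities are well defined, positive and continuous in $\delta$.

Our first proposition is the form of \eqref{Kuz} that we need.

\begin{proposition}\label{prop_moments}
Let $\varphi$ be a polynomial of degree $N$ with positive leading coefficient, and assume that $\varphi^*$ has no zeros in $\overline\D$. Put $U:=\varphi^*+\varphi$ and $V:=\varphi^*-\varphi$. Let $\Psi$ be analytic in $\D$ and continuous in $\overline\D$, with $\re\Psi>0$ on $\T$ and $\Psi(0)=1$. Then the weights
\begin{equation}\label{W}
W:=\frac{4\re\Psi}{|\Psi U+V|^2}\qquad\text{and}\qquad\frac1{|\varphi|^2}
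\end{equation}
have identical moments of orders $|k|\le N$. For every measure $\mu$ with these moments, $\varphi_N(z;\mu)=\varphi(z)$.
\end{proposition}

\begin{proof}
Let $f:=(1-\Psi)/(1+\Psi)$, so that $f(0)=0$ and $|f|<1$ in $\overline\D$. On $\T$ we have
$$
W=\frac{1-|f|^2}{|\varphi^*-f\varphi|^2}=\frac1{|\varphi|^2}+2\re\frac{z^Nf}{\varphi^*(\varphi^*-f\varphi)}.
$$
Since $|\varphi/\varphi^*|\le1$ in $\overline\D$, the last fraction is analytic in $\D$ and continuous in $\overline\D$. It vanishes at $0$ to order at least $N+1$, so it contributes nothing to the moments in question. Finally, $\int\varphi\bar z^k|\varphi|^{-2}\dd m=\int z^{N-k}/\varphi^*\dd m=0$ for $0\le k<N$, and $\varphi$ has norm one for the weight $|\varphi|^{-2}$.
\end{proof}

The next two propositions give the upper bounds. For a continuous function $\sigma\ge0$ on $\T$, not identically zero, put
$$
\sigma_N(\zeta):=(1-|\zeta|^N)^2\inf_{S\in\mathcal P_N}\frac{\int|S|^2\sigma P_\zeta\dd m}{|S(\zeta)|^2+|S^*(\zeta)|^2}>0,\qquad\zeta\in\D.
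$$

\begin{proposition}\label{prop_sector}
Let $\mu\ge\sigma m$ be a probability measure and let $N\ge1$. Assume that $Q\in\mathcal P_N$ satisfies $Q=Q^*$, has norm one in $L^2(\mu)$, and is orthogonal to $z,\dots,z^{N-1}$. Define
$$
G(\zeta):=\int\frac{\overline{Q(z)}}{1-\zeta\bar z}\,\mu(\mathrm dz),\qquad H(\zeta):=2Q(\zeta)G(\zeta).
$$
Then for all $\zeta\in\D$
\begin{equation}\label{sector}
\re H(\zeta)=\int|Q|^2P_\zeta\dd\mu>0,\qquad 1-|\sin\arg H(\zeta)|\ge\frac{\sigma_N(\zeta)}{\int P_\zeta\dd\mu}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $\zeta$, and let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(P_\zeta\mu)$. The numbers $g_j:=\int\bar z^j\bar Q\dd\mu$ vanish for $-N<j<0$, and $g_{-N-j}=\bar g_j$ because $Q=Q^*$. Expanding $P_\zeta$ in its Fourier series, we obtain
\begin{equation}\label{pairing}
\langle S,Q\rangle=S(\zeta)G(\zeta)+\overline{S^*(\zeta)G(\zeta)}
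\end{equation}
for $S=1,z,\dots,z^N$, and hence for all $S\in\mathcal P_N$. The choice $S=Q$ gives the first claim.

Let $k\in\mathcal P_N$ be the reproducing kernel at $\zeta$. Then $\langle S,k\rangle=S(\zeta)$ and $\langle S,k^*\rangle=\overline{S^*(\zeta)}$. Thus \eqref{pairing} says that $Q=\overline{G(\zeta)}k+G(\zeta)k^*$, and therefore
$$
H(\zeta)=2|G(\zeta)|^2k(\zeta)+2G(\zeta)^2k^*(\zeta).
$$
It follows that $|\sin\arg H(\zeta)|\le\rho:=|k^*(\zeta)|/k(\zeta)$.

The Gram matrix of $k,k^*$ has eigenvalues $k(\zeta)(1\pm\rho)$. The larger one is the squared norm of the map $S\mapsto(S(\zeta),\overline{S^*(\zeta)})$. Since $\mu\ge\sigma m$, this gives
\begin{equation}\label{gram1}
k(\zeta)(1+\rho)\le(1-|\zeta|^N)^2/\sigma_N(\zeta).
\end{equation}
Now take $S=1-\bar\zeta^Nz^N$, which is orthogonal to $k^*$. The component of $k$ orthogonal to $k^*$ has squared norm $k(\zeta)(1-\rho^2)$. By the Cauchy--Schwarz inequality,
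\begin{equation}\label{gram2}
(1-|\zeta|^{2N})^2=|\langle S,k\rangle|^2\le k(\zeta)(1-\rho^2)(1+|\zeta|^N)^2\int P_\zeta\dd\mu.
\end{equation}
Combining \eqref{gram1} and \eqref{gram2}, we get $1-\rho\ge\sigma_N(\zeta)/\int P_\zeta\dd\mu$.
\end{proof}

In the next statement $N$ tends to infinity along a sequence, and $\mu_N,Q_N,H_N$ are as in Proposition \ref{prop_sector}. We put
$$
r_1:=1-N^{-1/3},\qquad r_2:=1-N^{-2/3},\qquad\varrho:=r_1/r_2,
$$
so that $1-\varrho\sim1-r_1$. We define $\gamma_N:\T\to(0,\pi/2]$ by
\begin{equation}\label{gammaN}
1-\cos\gamma_N(\xi)=\frac{\sigma_N(r_2\xi)}{\int P_{r_2\xi}\dd\mu_N}.
\end{equation}
By \eqref{sector},
\begin{equation}\label{argH}
|\arg H_N(r_2\xi)|\le\pi/2-\gamma_N(\xi),\qquad\xi\in\T.
\end{equation}

\begin{proposition}\label{prop_upper}
Let $\sigma\equiv\delta$ or $\sigma(e^{\ii\theta})=\pi\delta|\sin\theta|$.
\begin{itemize}
\item[(i)] If $z_0\in\T$ and $\sigma(z_0)>0$, then
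$$
|Q_N(z_0)|^2\le(1+o(1))\frac{N(1-r_1)}{2\sigma(z_0)}|H_N(r_1z_0)|.
$$
\item[(ii)] Let $K_N\ge0$ converge a.e.\ on $\T$ to a finite positive function $K$. Suppose that for some $\lambda>0$ the function $\gamma:=y(\lambda\sigma/K)$ satisfies $\int\sigma(1-\cos\gamma)^{-1}\dd m=1$. Then
$$
\liminf_{N\to\infty}\int K_N\gamma_N\dd m\ge\int K\gamma\dd m.
$$
\end{itemize}
\end{proposition}

\begin{proof}
For each $\xi\in\T$, the value $\sigma(\xi)$ is the supremum of $|q(\xi)|^2$ over polynomials $q$ with $|q|^2\le\sigma$ on $\T$. In the second case, approximate $\min(L,\pi\delta/|\sin\theta|)$ from below by a positive trigonometric polynomial, multiply by $\sin^2\theta$, apply the Fej\'er--Riesz theorem, and let $L\to\infty$. Fix such a $q$, of degree $j$.

The orthonormal polynomials of the weight $P_r$ are $1$ and $z^{i-1}(z-r)/\sqrt{1-r^2}$, $i\ge1$. After a rotation, the Cauchy--Schwarz inequality gives
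$$
|q(z_0)Q_N(z_0)|^2\le\Big(1+(N+j)\frac{1-r_1}{1+r_1}\Big)\int|qQ_N|^2P_{r_1z_0}\dd m.
$$
By \eqref{sector}, the integral is at most $|H_N(r_1z_0)|$. Since $N(1-r_1)\to\infty$, this proves (i).

In $L^2(P_\zeta m)$ the reproducing kernel of $\mathcal P_{N+j}$ at $\zeta$ is $1$, and its reversal is $z^{N+j}$. Their Gram matrix has norm at most $1+|\zeta|^N$. Hence, for $S\in\mathcal P_N$,
$$
|q(\zeta)S(\zeta)|^2+|q^*(\zeta)S^*(\zeta)|^2\le(1+|\zeta|^N)\int|S|^2\sigma P_\zeta\dd m,
$$
where $q^*$ is the reversal in $\mathcal P_j$. Since $r_2\to1$, $r_2^N\to0$ and $|q^*|=|q|$ on $\T$, we conclude that $\liminf\sigma_N(r_2\xi)\ge\sigma(\xi)$ for every $\xi\in\T$.

Put $\mathfrak m(K,L):=\inf_{0<\alpha\le\pi/2}\big(K\alpha+L/(1-\cos\alpha)\big)$. This function is nondecreasing in each variable and continuous for $K,L>0$. The denominator in \eqref{gammaN} has mean one over $\xi\in\T$, so
$$
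\int K_N\gamma_N\dd m+\lambda\ge\int\mathfrak m\big(K_N(\xi),\lambda\sigma_N(r_2\xi)\big)\,m(\mathrm d\xi).
$$
By Fatou's lemma, the lower limit of the right-hand side is at least $\int\mathfrak m(K,\lambda\sigma)\dd m$. By Definition \ref{def_y} this equals $\int K\gamma\dd m+\lambda$, which proves (ii).
\end{proof}

We turn to the construction. Fix $z_0\in\T$ with $z_0=1$ or $\im z_0>0$. Put $Z:=\{z_0,\bar z_0\}$, a set of one or two points, and $d(z):=\operatorname{dist}(z,Z)$.

\begin{definition}
Let $\mathcal C$ be the class of real analytic functions $F$ in $\D$ with $\re F>0$ such that
\begin{itemize}
\item[(i)] $F$ is continuous in $\overline\D\setminus Z$ and locally H\"older continuous on $\T\setminus Z$;
\item[(ii)] $\re F\asymp d^{-2/3}$ on $\T\setminus Z$;
\item[(iii)] $(1-\bar z_0z)F(z)\to2\beta(F)\in(0,\infty)$ as $z\to z_0$ in $\overline\D$.
\end{itemize}
\end{definition}

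By the Herglotz representation, each $F\in\mathcal C$ can be written as
\begin{equation}\label{split}
F=\beta(F)\Sigma+F_0,\qquad\Sigma(z):=\sum_{v\in Z}\frac{v+z}{v-z},
\end{equation}
where $\re F_0$ is the Poisson integral of the boundary values of $\re F$. Comparison with $\sum_{v\in Z}\re(1-\bar vz)^{-2/3}$ shows that $\re F_0\asymp d^{-2/3}$ throughout $\D$. Also, $d(z)F_0(z)\to0$ as $d(z)\to0$.

\begin{proposition}\label{prop_lower}
Let $B,F\in\mathcal C$ with $F(0)=1$, and put
$$
\beta_1:=\beta(B),\qquad\beta_2:=\beta(F),\qquad a:=(1/\beta_1+1/\beta_2)^{-1}.
$$
Let $\sigma$ be positive, even and continuous on $\T$. Let $c$ be even and locally H\"older continuous on $\T\setminus Z$, with
\begin{equation}\label{cond_c}
c\asymp d^{-5/6},\qquad c\,\Big(1-\Big|\frac{F-\bar B}{F+B}\Big|\Big)\ge\sigma.
\end{equation}
Then for every $\eps\in(0,1)$ and all large $N$ there is an even continuous weight $w_N\ge(1-\eps)\sigma$ such that $\varphi:=\varphi_N(\cdot\,;w_Nm)$ satisfies
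$$
\varphi(z_0)=\varphi^*(z_0),\qquad\frac{\varphi(0)}{\varphi^*(0)}=\frac{B(0)-1}{B(0)+1},
$$
and, as $N\to\infty$,
$$
\frac{|\varphi(z_0)|^2}{N}\to\frac a{\sigma(z_0)},\qquad\int w_N\dd m\to\int c\dd m.
$$
\end{proposition}

\begin{proof}
It suffices to obtain $w_N\ge(1-6\eps)\sigma$ for small $\eps$. Throughout, $N$ is large.

\medskip\noindent
{\bf Step 1: smoothing the data.}
Let $E$ be the outer function with $E(0)>0$ and $|E|^2=1/(c\re B)\asymp d^{3/2}$ on $\T$. It is real, and it is continuous and zero-free in $\overline\D\setminus Z$. The function $\log E-\frac34\sum_{v\in Z}\log(1-\bar vz)$ has bounded real part. Hence $|E|\asymp d^{3/4}$ and $|E'/E|\lesssim1/(1-|z|)$ in $\D$. Choose $r\in(0,1)$ such that
$$
\beta_1^2N|E(rz_0)|^2=a/\sigma(z_0).
$$
Then $\ell:=1-r\asymp N^{-2/3}$. Put $d_N:=d+\ell$, so that $d(rz)\asymp d_N(z)$ in $\overline\D$.

The function $\Lambda(z):=\ii\log\big((1-\bar z_0z)/(1-z_0z)\big)$ is real and has bounded real part. For $0\le t\le10/\log N$, let $E_N$ be the Taylor polynomial of degree $\lfloor N/4\rfloor$ of $E(rz)e^{t\Lambda(rz)}$. With the notation of \eqref{split}, let $p$ be the Taylor polynomial of the same degree of $B_0(rz)$, and put
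$$
B_N:=\beta_1\Sigma+p,\qquad F_N(z):=\beta_2\Sigma(z)+F_0(rz).
$$
The Taylor coefficients of $Ee^{t\Lambda}$ and $B_0$ are bounded, and $N\ell\asymp N^{1/3}$. So the truncation errors and their derivatives are smaller than any power of $1/N$ in $\overline\D$.

We choose $t$ so that
\begin{equation}\label{phase}
z_0^N\overline{E_N(z_0)}=E_N(z_0)=:e_0.
\end{equation}
For $z_0=1$ this holds with $t=0$. Otherwise $\im\Lambda(rz_0)=\log\ell+O(1)$, so $\arg E_N(z_0)$ changes by more than $\pi$ as $t$ runs through its interval, and a suitable $t$ exists. We now have the following properties:
\begin{itemize}
\item[(a)] $|E_N|\asymp d_N^{3/4}$ and $|E_N'/E_N|\lesssim1/\ell$ in $\overline\D$, and $\beta_1^2N|e_0|^2\to a/\sigma(z_0)$;
\item[(b)] $\re B_N\asymp\re F_N\asymp d_N^{-2/3}$ on $\T\setminus Z$, and both real parts are positive in $\D$;
\item[(c)] $(1-\bar z_0z)B_N\to2\beta_1$ and $(1-\bar z_0z)F_N\to2\beta_2$ as $(z,N)\to(z_0,\infty)$;
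\item[(d)] $E_N,B_N,F_N$ converge to $E,B,F$ uniformly on compact subsets of $\T\setminus Z$.
\end{itemize}

\medskip\noindent
{\bf Step 2: the polynomial.}
On $\T\setminus Z$ define
\begin{equation}\label{UV}
V:=E_N-z^N\overline{E_N},\qquad
U:=E_NB_N+z^N\overline{E_NB_N}=B_NV+2z^N\overline{E_N}\re B_N.
\end{equation}
The polynomial $V\in\mathcal P_N$ vanishes on $Z$ by \eqref{phase}. Since $\overline\Sigma=-\Sigma$ on $\T$, we have $U=\beta_1\Sigma V+E_Np+z^N\overline{E_Np}\in\mathcal P_N$. Also $U^*=U$ and $V^*=-V$. We set $\varphi:=(U-V)/2$, so that $\varphi^*=(U+V)/2$.

Write $z=z_0\xi$ and $D(\xi):=1+\xi+\dots+\xi^{N-1}$. For $\xi\in\T$ with $|1-\xi|\le\ell$, properties (a)--(c) and \eqref{phase}, \eqref{UV} give, uniformly in $\xi$,
\begin{equation}\label{local}
V=e_0\big(1-\xi^N+O(|1-\xi|/\ell)\big),\qquad
U=e_0\big((2\beta_1+o(1))D(\xi)+O(1/\ell)\big).
\end{equation}
In particular $\varphi(z_0)=\varphi^*(z_0)=(1+o(1))\beta_1Ne_0$. By (a), $|\varphi(z_0)|^2/N\to a/\sigma(z_0)$.

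Next,
\begin{equation}\label{g}
2\varphi^*=E_N(B_N+1)(1+g),\qquad g:=\frac{z^N\overline{E_N(B_N-1)}}{E_N(B_N+1)}\quad\text{on }\T\setminus Z.
\end{equation}
The function $g$ extends to a rational function without poles in $\overline\D$, since the simple poles of the numerator and denominator on $Z$ cancel. It vanishes at $0$ to order at least $N/2$, and $|g|<1$ on $\T\setminus Z$. Thus $|g|<1$ in $\D$, and $\varphi^*$ has no zeros in $\overline\D\setminus Z$. We have just seen that it does not vanish on $Z$. Finally, $U(0)=E(0)B(0)$ and $V(0)=E(0)$. This shows that $\varphi^*(0)>0$ and gives the stated value of $\varphi(0)/\varphi^*(0)$. So Proposition \ref{prop_moments} applies to $\varphi$.

\medskip\noindent
{\bf Step 3: the total mass.}
From \eqref{g} we obtain
$$
\frac1{|\varphi|^2}=c_N\,\frac{1-|g|^2}{|1+g|^2},\qquad c_N:=\frac1{|E_N|^2\re B_N}\asymp d_N^{-5/6}.
$$
Let $m_N$ be the Herglotz measure of $(1-g)/(1+g)$. Then $\int|\varphi|^{-2}\dd m=\int_{\T\setminus Z}c_N\dd m_N$. The measures $m_N$ and $m$ have identical moments of orders $|k|<N/2$. Hence $m_N\to m$ weakly, and $\int(1-r\bar vz)^{-9/10}\dd m_N\to1$ for $v\in Z$. Taking real parts gives $\int d_N^{-9/10}\dd m_N\lesssim1$. So the set $\{0<d\le\eta\}$ contributes $O((\eta+\ell)^{1/15})$ to $\int c_N\dd m_N$, uniformly in $\eta$. Away from $Z$ we have $c_N\to c$ uniformly. Therefore
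\begin{equation}\label{mass}
\int|\varphi|^{-2}\dd m\to\int c\dd m.
\end{equation}

\medskip\noindent
{\bf Step 4: the choice of $\Psi$.}
Consider the rational function
$$
\Omega(\xi):=\frac{1-\xi^N}{1-\xi D(\xi)/N}=\Big(\frac1{1-\xi^N}-\frac{\xi}{N(1-\xi)}\Big)^{-1}.
$$
The only zero of $1-\xi D/N$ in $\overline\D$ is a simple zero at $1$, so $\Omega$ is analytic in $\overline\D$. On $\T$ we have $2\re(1/\Omega)=1+1/N$. Consequently
\begin{equation}\label{Omega}
|\Omega|^2\le2\re\Omega,\qquad|\Omega|\le2,\qquad\Omega=1-\xi^N+\xi D\Omega/N.
\end{equation}
Let $L_v$, $v\in Z$, be the Lagrange basis polynomials for the nodes $Z$ (with $L_1\equiv1$ if $Z=\{1\}$). Put
$$
\psi(z):=\frac1{2aN}\Big(\eps+\sum_{v\in Z}L_v(z)\Omega(\bar vz)\Big),\qquad
\Psi:=\frac{1/F_N+\psi}{1+\psi(0)}.
$$
Then $\psi=O(1/N)$. The function $\Psi$ is real and continuous in $\overline\D$, and $\Psi(0)=1$. We estimate the weight $W$ in \eqref{W} on three parts of $\T$. The estimates will also show that $\re\Psi>0$ on $\T$. Since $W$ is even, we do not need to treat $\bar z_0$ separately.

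{\it The region $d\le\eta\ell$}, where $\eta\in(0,1)$. With $z=z_0\xi$, property (c) gives
$$
\Psi=\frac{1-\xi}{2\beta_2}(1+o(1))+\frac{\eps+\Omega(\xi)+o(1)}{2aN}.
$$
We substitute \eqref{local} and use $|D|\le N$, $N\ell\to\infty$, $1+\beta_1/\beta_2=\beta_1/a$ and the last identity in \eqref{Omega}. The result is
\begin{align*}
\frac{\Psi U+V}{e_0}&=\frac{\beta_1}a\Big(1-\xi^N+\frac DN(\Omega+\eps)\Big)+O(\eta)+o(1)\\
&=\frac{\beta_1}a\Big(\Omega+\frac{\eps D}N\Big)+O(\eta)+o(1).
\end{align*}
Fix $\eta$ so small that $|\Psi U+V|\le(\beta_1|e_0|/a)(|\Omega|+2\eps)$ for large $N$. Since $\re(1/F_N)\ge0$, the first inequality in \eqref{Omega} gives $4\re\Psi\ge(|\Omega|^2+\eps)/(aN)$. Moreover $(|\Omega|+2\eps)^2\le(1+4\eps)(|\Omega|^2+\eps)$. By (a),
\begin{equation}\label{region1}
W\ge\frac{a}{(1+4\eps)\beta_1^2N|e_0|^2}\ge(1-5\eps)\sigma.
\end{equation}

{\it The region $\eta\ell\le d\le\rho$.} By (c), if $\rho$ is small then $|B_N|\asymp|F_N|\asymp1/d$ here. By (b),
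$$
\re(1/F_N)\asymp d^2d_N^{-2/3}\gtrsim\eta^2d_N^{4/3}\gtrsim\eta^2N^{-8/9},
$$
which dominates $\psi$. Thus $\re\Psi\gtrsim\eta^2d_N^{4/3}$ and $|\Psi|\lesssim d$. From \eqref{UV} we get $|\Psi U+V|\lesssim|E_N|\asymp d_N^{3/4}$. Hence $W\gtrsim\eta^2d_N^{-1/6}$, with a constant independent of $\rho$. We fix $\rho$ so small that
\begin{equation}\label{region2}
W\ge\max\sigma
\end{equation}
in this region for large $N$.

{\it The region $d\ge\rho/2$.} Here $\Psi\to1/F$ uniformly. By (d), \eqref{UV} and the identity $|F+B|^2-|F-\bar B|^2=4\re F\re B$, we have, uniformly,
\begin{equation}\label{region3}
W=c\,\frac{1-|\omega|^2}{|1-\omega z^N|^2}+o(1),\qquad\omega:=\frac{\bar E}{E}\cdot\frac{F-\bar B}{F+B}.
\end{equation}

\medskip\noindent
{\bf Step 5: removing the last loss.}
The minimum of the Poisson kernel in \eqref{region3} is $(1-|\omega|)/(1+|\omega|)$, whereas \eqref{cond_c} involves $1-|\omega|$. We correct this by changing only the higher harmonics. Choose $q<1$ so close to $1$ that $c(1-|\omega|/q)\ge(1-\eps)\sigma$ for $d\ge\rho/2$. Write $\omega=|\omega|u$ with $|u|=1$, and for $\xi\in\T$ put
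$$
R(z,\xi):=2\re\sum_{j\ge2}\big(|\omega|q^{j-1}-|\omega|^j\big)u^j\xi^j.
$$
For $d\ge\rho/2$ the series converges uniformly and its coefficients are continuous in $z$, also at the zeros of $\omega$. Summing the Fourier series, we find
$$
\frac{1-|\omega|^2}{|1-\omega\xi|^2}+R(z,\xi)=1-\frac{|\omega|}q+\frac{|\omega|}q\cdot\frac{1-q^2}{|1-qu\xi|^2}\ge1-\frac{|\omega|}q.
$$
Let $\chi:\T\to[0,1]$ be continuous, equal to $0$ for $d\le\rho/2$ and to $1$ for $d\ge\rho$. By \eqref{region1}--\eqref{region3},
$$
W+\chi c\,R(z,z^N)=(1-\chi)W+\chi\big(W+cR(z,z^N)\big)\ge(1-5\eps)\sigma\quad\text{on }\T.
$$
Approximate $\chi cR(z,\xi)$ uniformly, within $\eps\min\sigma$, by a finite sum $2\re\sum_{j\ge2}t_j(z)\xi^j$, where the $t_j$ are trigonometric polynomials independent of $N$. Then
$$
w:=W+2\re\sum_{j\ge2}t_j(z)z^{jN}\ge(1-6\eps)\sigma.
$$
For large $N$ the added sum has no frequencies in $[-N,N]$. By Proposition \ref{prop_moments}, $w$ has the same moments of orders $|k|\le N$ as the even weight $|\varphi|^{-2}$. The same is true of $w_N(z):=(w(z)+w(\bar z))/2$. Hence $\varphi$ is the orthonormal polynomial of $w_N$, and \eqref{mass} completes the proof.
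\end{proof}

We can now solve the problem on the circle.

\begin{theorem}\label{thm1}
For every $\delta\in(0,1)$,
$$
\lim_{n\to\infty}\frac{M_{n,\delta}^2}{n}=\frac{e^{-I(\delta)}}{\delta}.
$$
\end{theorem}

\begin{proof}
{\it The upper bound.} By rotation invariance it suffices to bound $|\varphi_n(1)|$, where $\varphi_n$ belongs to a probability measure $\mu\ge\delta m$ that may depend on $n$. Put $N:=2n+1$. Let $\mu_N$ be the measure that is invariant under $\zeta\mapsto-\zeta$ and is mapped to $\mu$ by $\zeta\mapsto\zeta^2$. Then $\mu_N\ge\delta m$. Choose $u\in\T$ with $u\varphi_n(1)\ge0$ and set
$$
Q_N(\zeta):=\big(u\zeta\varphi_n(\zeta^2)+\bar u\varphi_n^*(\zeta^2)\big)/\sqrt2,
$$
where $\varphi_n^*$ is the reversal in $\mathcal P_n$. The two terms are reversals of each other in $\mathcal P_N$. They are orthogonal to each other and to $\zeta,\dots,\zeta^{N-1}$ in $L^2(\mu_N)$. So $Q_N$ satisfies the assumptions of Proposition \ref{prop_sector}, and $|Q_N(1)|^2=2|\varphi_n(1)|^2$. Since $\varphi_n^*(0)\int\overline{\varphi_n^*}\dd\mu=1$, we have $H_N(0)=1$.

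The Schwarz formula for $\log H_N(r_2\zeta)$ gives
$$
\log|H_N(r_1)|=\int k_\varrho(\theta)\arg H_N(r_2e^{\ii\theta})\dd m,\qquad
k_\varrho(\theta):=\frac{2\varrho\sin\theta}{1-2\varrho\cos\theta+\varrho^2}.
$$
We have $\frac\pi2\int|k_\varrho|\dd m=\log\frac{1+\varrho}{1-\varrho}$ and $\gamma_N(-\xi)=\gamma_N(\xi)$. Therefore \eqref{argH} yields
$$
\log|H_N(r_1)|\le\log\frac{1+\varrho}{1-\varrho}-\int K_N\gamma_N\dd m,\qquad
K_N:=\frac{|k_\varrho(\theta)|+|k_\varrho(\theta+\pi)|}2.
$$
Here $K_N\to1/|\sin\theta|$ a.e. Proposition \ref{prop_upper}(ii) with $\lambda=\kappa/\delta$ shows that the lower limit of the integral is at least $I(\delta)$. Thus $(1-r_1)|H_N(r_1)|\le2e^{-I(\delta)}+o(1)$, and Proposition \ref{prop_upper}(i) gives
$$
2|\varphi_n(1)|^2\le(2n+1)\big(e^{-I(\delta)}/\delta+o(1)\big).
$$

{\it The lower bound.} Fix $\delta_1\in(\delta,1)$, and let $\kappa$ and $I$ correspond to $\delta_1$. Let $h$ be the analytic function in $\D$ with $h(0)=0$ and
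$$
\im h(e^{\ii\theta})=\sgn(\sin\theta)\,y(\kappa|\sin\theta|).
$$
It is real, odd and H\"older continuous in $\overline\D$. By the Schwarz formula, $h(1)=\int\cot(\theta/2)\im h\dd m=I$. The function
$$
H(\zeta):=\frac{1+\zeta}{1-\zeta}\,e^{-h(\zeta)}
$$
has boundary argument $\sgn(\sin\theta)(\pi/2-y(\kappa|\sin\theta|))$, so $\re H>0$. Also $H(-\zeta)=1/H(\zeta)$. Hence there is a real analytic function $b$ with $|b|<1$ in $\overline\D\setminus\{1\}$ such that
$$
\frac{H(\zeta)-1}{H(\zeta)+1}=\zeta b(z),\qquad z=\zeta^2.
$$
We take $z_0=1$ and
$$
B:=\frac{1+b}{1-b},\qquad F:=\frac{1+zb}{1-zb}.
$$
As $\zeta\to1$ we have $1-\zeta b\sim e^I(1-\zeta)$. Therefore
$$
1-b\sim\tfrac12(e^I-1)(1-z),\qquad 1-zb\sim\tfrac12(e^I+1)(1-z).
$$
For $z=e^{\ii\theta}$ put $\gamma(z):=y(\kappa|\sin(\theta/2)|)\asymp d^{1/3}$. Then, on $\T\setminus\{1\}$,
$$
1-|b|^2=\frac{4|H|\sin\gamma}{|H+1|^2}\asymp d^{4/3},\qquad
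\Big|\frac{F-\bar B}{F+B}\Big|=\frac{|zb-\bar b|}{|1-zb^2|}=\frac{|\im H|}{|H|}=\cos\gamma.
$$
It follows that $B,F\in\mathcal C$, with $1/\beta_1=(e^I-1)/2$ and $1/\beta_2=(e^I+1)/2$. So $a=e^{-I}$. Condition \eqref{cond_c} holds with
$$
\sigma:=\delta_1,\qquad c:=\frac{\delta_1}{1-\cos\gamma}\max\big(1,(\eps/d)^{1/6}\big).
$$
By \eqref{I_circle} and dominated convergence, $\int c\dd m$ decreases to $1$ as $\eps\to0$.

Take $\eps$ small and apply Proposition \ref{prop_lower} with $N=n$. For large $n$ the probability density $w_n/\int w_n\dd m$ is at least $\delta$. This normalization multiplies $|\varphi(1)|^2$ by $\int w_n\dd m$, whose limit is at least $1$. Hence $\liminf M_{n,\delta}^2/n\ge e^{-I(\delta_1)}/\delta_1$. It remains to let $\delta_1\downarrow\delta$.
\end{proof}

The same propositions settle the problem on the interval, where Steklov posed it.

\begin{theorem}\label{thm2}
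For every $\delta\in(0,1/2)$ and $x\in(-1,1)$,
$$
\lim_{n\to\infty}\frac{M_{n,\delta}(x)^2}{n}=\frac{e^{-I(\delta,x)}}{\pi\delta\sqrt{1-x^2}}.
$$
\end{theorem}

\begin{proof}
Put $N:=2n$, $J(z):=(z+1/z)/2$ and $z_0:=x+\ii\sqrt{1-x^2}$. The map $e^{\ii\theta}\mapsto t=\cos\theta$ identifies even measures $\mu$ on $\T$ with measures $\nu$ on $[-1,1]$. The condition $\nu(\mathrm dt)\ge\delta\dd t$ becomes $\mu\ge\pi\delta|\sin\theta|\,m$. We will use the following form of the Schwarz formula. If $f$ is real, $f(0)=0$ and $\im f$ is bounded in $\D$, then
\begin{equation}\label{schwarz}
f(\zeta)=\int\frac{\sin\theta\,\im f(e^{\ii\theta})}{J(\zeta)-\cos\theta}\dd m
=\frac1\pi\int_{-1}^1\frac{\im f(e^{\ii\arccos t})}{J(\zeta)-t}\dd t.
\end{equation}

{\it The upper bound.} The polynomial $Q_N(z):=z^np_n(J(z);\nu)$ satisfies the assumptions of Proposition \ref{prop_sector} with $\sigma=\pi\delta|\sin\theta|$. The function $H_N$ is real, so $H_N(0)=1$. Let $J_0:=J(\varrho z_0)$. Applying \eqref{schwarz} to $\log H_N(r_2\zeta)$ and using \eqref{argH}, we get
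$$
\log|H_N(r_1z_0)|\le\int K_N\Big(\frac\pi2-\gamma_N\Big)\dd m,\qquad
K_N:=\Big|\re\frac{\sin\theta}{J_0-\cos\theta}\Big|.
$$
Since $\re J_0\to x$ and $|\im J_0|\sim(1-\varrho)\sqrt{1-x^2}$, we have
$$
\frac\pi2\int K_N\dd m=\frac12\log\frac{|J_0^2-1|}{(\im J_0)^2}=\log\frac1{1-\varrho}+o(1).
$$
Moreover $K_N\to|\sin\theta|/|x-\cos\theta|$ a.e. Proposition \ref{prop_upper}(ii) with $\lambda=\kappa_x/(\pi\delta)$ gives $(1-r_1)|H_N(r_1z_0)|\le e^{-I(\delta,x)}+o(1)$. The upper bound now follows from Proposition \ref{prop_upper}(i).

{\it The lower bound.} Fix $\delta_1\in(\delta,1/2)$ and let $\kappa_x$ correspond to $\delta_1$. For small $\eps>0$ put
$$
\gamma(t):=\max\Big(y(\kappa_x|t-x|),\;\frac\pi2-\frac{1-t^2}\eps\Big),\qquad
I_\eps:=\frac1\pi\int_{-1}^1\frac{\gamma(t)}{|t-x|}\dd t.
$$
Then $\gamma(\pm1)=\pi/2$ and $\gamma(t)\asymp|t-x|^{1/3}$, and $I_\eps\to I(\delta_1,x)$ as $\eps\to0$. Define
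\begin{align*}
H(z)&:=\exp\Big(\frac1\pi\int_{-1}^1\frac{\sgn(x-t)(\pi/2-\gamma(t))}{J(z)-t}\dd t\Big)\\
&=\frac{1-z^2}{1-2xz+z^2}\exp\Big(-\frac1\pi\int_{-1}^1\frac{\sgn(x-t)\gamma(t)}{J(z)-t}\dd t\Big).
\end{align*}
By \eqref{schwarz}, the boundary argument of $H$ has modulus $\pi/2-\gamma(\cos\theta)$. It is locally H\"older continuous on $\T\setminus Z$, including at $\pm1$. The density in the last integral is H\"older continuous near $x$, so $(1-\bar z_0z)H(z)\to e^{-I_\eps}$ as $z\to z_0$. Thus $|H|\asymp1/d$ and $\re H=|H|\sin\gamma\asymp d^{-2/3}$ on $\T$. We conclude that $H\in\mathcal C$, with $H(0)=1$ and $\beta(H)=e^{-I_\eps}/2$.

Take $B=F=H$. Then $a=e^{-I_\eps}/4$ and $|F-\bar B|/|F+B|=\cos\gamma$. Condition \eqref{cond_c} holds with
$$
\sigma:=\pi\delta_1|\sin\theta|+\eps,\qquad c:=\frac{\sigma}{1-\cos\gamma(\cos\theta)}\max\big(1,(\eps/d)^{1/6}\big).
$$
By \eqref{I_interval} and dominated convergence, $\int c\dd m\to1$ as $\eps\to0$.

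Let $w_N$ and $\varphi$ be given by Proposition \ref{prop_lower}, and let $\nu$ be the probability measure on $[-1,1]$ corresponding to $w_N/\int w_N\dd m$. For small $\eps$ and large $n$ we have $\nu(\mathrm dt)\ge\delta\dd t$. The function $z^{-n}(\varphi+\varphi^*)$ is a polynomial of degree $n$ in $\cos\theta$ that is orthogonal to all polynomials of lower degree. Since $B(0)=1$, we have $\varphi(0)=0$. Hence $\varphi$ is orthogonal to $\varphi^*$, and $\varphi+\varphi^*$ has squared norm $2$ for the weight $w_N$. Therefore
$$
\frac{p_n(x;\nu)^2}{n}=\frac{2|\varphi(z_0)|^2}{n}\int w_N\dd m\;\longrightarrow\;\frac{e^{-I_\eps}}{\sigma(z_0)}\int c\dd m.
$$
Letting $\eps\to0$ and then $\delta_1\downarrow\delta$ completes the proof.
\end{proof}

\begin{remark}
The upper bounds hold for arbitrary measures, while the weights $w_N$ are continuous on $\T$. So both limits are unchanged if the suprema are restricted to absolutely continuous measures.
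\end{remark}

\begin{remark}
The proofs explain the form of \eqref{I_circle} and \eqref{I_interval}. To bring $|\arg H|$ within $\gamma$ of $\pi/2$ near a point, one has to spend a mean density of at least $\sigma/(1-\cos\gamma)$ there. The function $y$ describes the best way to distribute a unit of mass for this purpose. The optimal mean density grows like the power $-2/3$ of the distance to the point where the polynomial is large.
\end{remark}

\section{Explicit values and connections with the earlier bounds}\label{sec_explicit}

The substitution \eqref{tau} gives
\begin{equation}\label{int1}
\int_0^1\frac{\mathrm ds}{1-\cos y(s)}=\int_0^1\frac{3+\tau^2}{1+\tau^2}\dd\tau=1+\frac\pi2
\end{equation}
and
\begin{equation}\label{int2}
\int_0^1\frac{y(s)}s\dd s=2\int_0^1\Big(\frac3\tau-\frac{2\tau}{1+\tau^2}\Big)\arctan\tau\dd\tau=4\mathcal G+\frac\pi2\log2.
\end{equation}
Here we have used $\int_0^1\tau^{-1}\arctan\tau\dd\tau=\mathcal G$ and $\int_0^{\pi/4}\theta\tan\theta\dd\theta=\mathcal G/2-(\pi/8)\log2$.

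Consider first the interval, and suppose that $\pi\delta(1-|x|)\ge1-2\delta$. By \eqref{int1}, the first integral in \eqref{I_interval} equals $2+\pi/\kappa_x$ whenever $\kappa_x(1-|x|)\ge1$. Hence $\kappa_x=\pi\delta/(1-2\delta)$, and \eqref{int2} gives
$$
I(\delta,x)=\frac{8\mathcal G}\pi+\log\big(2\kappa_x\sqrt{1-x^2}\big).
$$
This proves \eqref{closed}. At $x=0$ the formula is valid for $1/(2+\pi)\le\delta<1/2$.

On the circle, the two upper bounds in \eqref{ADT} say that the limit in Theorem \ref{thm1} is at most $1/\delta$ and at most $(1-\delta)/\delta^2$. Since $I(\delta)>0$, the first bound is never attained. It is, however, correct to leading order for small $\delta$. Inserting $y(s)\sim(4s)^{1/3}$ into \eqref{I_circle}, we obtain
$$
I(\delta)\sim\sqrt{2\delta}\,\Big(\frac{\Gamma(1/6)}{\sqrt\pi\,\Gamma(2/3)}\Big)^{3/2},\qquad\delta\to0.
$$
As $\delta\to1$, formulas \eqref{I_circle}, \eqref{int1} and \eqref{int2} give $1/\delta-1\sim1/\kappa$ and $I(\delta)=8\mathcal G/\pi+\log(4\kappa)+o(1)$. Therefore
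$$
\lim_{n\to\infty}\frac{M_{n,\delta}^2}{n}\sim\frac{e^{-8\mathcal G/\pi}}4\,(1-\delta),\qquad\delta\to1.
$$
So the second bound has the right order as $\delta\to1$, but it exceeds the true limit by the factor $4e^{8\mathcal G/\pi}\approx41$.

Our arguments give no rate of convergence. A natural next problem is to find the second term in the asymptotics of $M_{n,\delta}$, and another is to treat the endpoints $x=\pm1$, where the formula of Theorem \ref{thm2} no longer applies.

\end{document}
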